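\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Static}{\mathrm{Static}}
\newcommand{\Adaptive}{\mathrm{Adaptive}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calV}{\mathcal{V}}

\title{A Constant Adaptivity Gap for Influence Maximization:\\ Martingales and Prices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Influence maximization} asks for $k$ seeds that reach as many vertices as possible, in expectation, in a network whose arcs are present independently at random.
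Under full-adoption feedback, an \emph{adaptive policy} sees the whole cascade of each seed before it picks the next, whereas a \emph{static policy} sees nothing.
The best known bounds on the ratio of their optimal values, the \emph{adaptivity gap}, are $5\sqrt{k}$ for undirected graphs and $\mathcal{O}(\log n/\log\log n)$ for directed graphs on $n$ vertices.
Both are due to de Azevedo and Hennebelle, who asked whether a universal constant bounds the gap.
We show that one does: the gap is at most $38$ on every directed graph, and the static greedy algorithm attains this guarantee.
The same bound holds under any matroid constraint.
The proof has two parts.
First, a comparison between two exploration martingales shows that $m$ rounds of feedback are worth only a factor $\mathcal{O}(\log m)$.
Second, a depletion process that buys seeds at slowly increasing prices removes the dependence on $m$.
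\end{abstract}

\section{Introduction}

A firm that gives its product to a few customers hopes that they will recommend it to others, who will recommend it in turn.
Deciding whom to approach is the problem of \emph{influence maximization}, which originates in the work of Domingos and Richardson~\cite{DomingosR01} and was cast as a discrete optimization problem by Kempe, Kleinberg, and Tardos~\cite{KempeKT03}.
We work in their \emph{independent cascade model}.
Every arc of a network is \emph{live} with a known probability, independently of the others, and a set of \emph{seeds} activates whatever it can reach along live arcs.
The expected number of activated vertices is monotone and submodular in the seed set, so the greedy algorithm finds $k$ seeds within a factor $1-1/e$ of the best $k$ seeds~\cite{KempeKT03,NemhauserWF78}.

This guarantee concerns \emph{static policies}, which commit to all seeds at once.
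An \emph{adaptive policy} places its seeds one after another.
With the \emph{full-adoption feedback} of Golovin and Krause~\cite{GolovinK11}, it waits for each cascade to end and sees every vertex that was reached.
Waiting takes time, and the \emph{adaptivity gap}~\cite{DeanGV04} measures what it can buy: it is the ratio of the best adaptive value to the best static value.

Chen and Peng~\cite{ChenP19} bounded this gap by constants on arborescences and one-directional bipartite graphs.
For arbitrary graphs on $n$ vertices, D'Angelo, Poddar, and Vinci~\cite{DAngeloPV23} proved a bound of $\lceil n^{1/3}\rceil$.
The strongest results so far are those of de Azevedo and Hennebelle~\cite{AzevedoH26}, who obtained $5\sqrt{k}$ for undirected graphs, $\mathcal{O}(\log n/\log\log n)$ for directed graphs, and a lower bound of $(3+\sqrt5)/2\approx2.618$.
For directed graphs, no bound depending on $k$ alone was known beyond the elementary bound of $k$.
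They singled out the existence of a constant bound as the most important remaining question, and we answer it affirmatively.

The obstacle is that all cascades run in the same random graph.
A seed can be worth very little on top of a fixed set $S$ on average, and yet be valuable in the rare realizations where earlier cascades have missed the region that it reaches.
An adaptive policy may choose among a great many such seeds, and it picks each one exactly when its rare event has occurred.
A union bound over the seeds controls this effect at the price of a dependence on $n$.
We take a union bound over rounds of feedback instead, and then arrange for few rounds to matter.

\subsection{Problem Definition}\label{sec:definition}

We largely follow the notation of~\cite{AzevedoH26}.
An instance $(V,\mathbf{p},\mathbf{w})$ has a set $V$ of $n$ vertices, arc probabilities $\mathbf{p}\in[0,1]^{V^2}$, and vertex weights $\mathbf{w}\in\mathbb{R}_{\ge0}^V$.
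Unit weights give the usual problem, and undirected instances are those with $p_{y,z}=p_{z,y}$ for all $y,z$.
The set $A\subseteq V^2$ of live arcs contains each arc $a$ independently with probability $p_a$.
An arc $(y,z)$ has \emph{tail} $y$ and \emph{head} $z$.

The \emph{cascade} $C(S)$ of $S\subseteq V$ consists of the vertices reachable from $S$ in $A$, including $S$ itself, and the \emph{influence} $\sigma(S)$ is its total weight.
We write
\[
    F(S)=\E[\sigma(S)]
    \qquad\text{and}\qquad
    F(v\mid S)=F(S\cup\{v\})-F(S),
\]
and we drop the braces around singletons.
For $U\subseteq V$, we use $F_U$ for the corresponding function in the instance induced on $U$.
Each $F_U$ is monotone and submodular, and $F_{U'}(S)\le F_U(S)$ whenever $S\subseteq U'\subseteq U$.

A \emph{policy with $m$ rounds} seeds sets $T_1,\dots,T_m\subseteq V$ in turn.
The set $T_j$ may be empty, and it may depend on the cascades of all earlier seeds and on external randomness independent of $A$.
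We call this information the \emph{history} before round $j$.
The vertices \emph{active} after round $j$ form the set $D_j=C(T_1\cup\dots\cup T_j)$, with $D_0=\emptyset$.
For such a policy $\pi$, we write $C(\pi)=D_m$, and $\sigma(\pi)$ for the weight of this set.
Its \emph{seed probabilities} are $x_v=\Pr(v\in T_1\cup\dots\cup T_m)$.
We let $S_{\mathbf{x}}$ contain each vertex $v$ with probability $x_v$, independently of the other vertices and of $A$.

The class $\Pi_k$ of adaptive policies with budget $k$ consists of the policies with $k$ rounds and at most one seed per round.
The adaptivity gap is the ratio of the two values
\[
    \Adaptive_k=\max_{\pi\in\Pi_k}\E[\sigma(\pi)]
    \qquad\text{and}\qquad
    \Static_k=\max_{|S|\le k}F(S).
\]

We use one property of the feedback throughout.
Whether a given history with active set $D$ occurs is decided by the external randomness and by the arcs with tail in $D$.
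Therefore:
\begin{equation}\label{eq:fresh}
\parbox{0.86\textwidth}{\emph{Conditional on a history with active set $D$, no arc from $D$ to $V\setminus D$ is live, and the arcs with tail outside $D$ are independent with their original probabilities.}}
\end{equation}
For the same reason, \eqref{eq:fresh} holds for the joint history of two policies that are run on the same realization $A$, with $D$ the union of their active sets.

\subsection{Our Results}

Our main result is a bound on the adaptivity gap that depends on neither the graph nor the budget.

\begin{theorem}[Directed graphs]\label{thm:main}
    For every instance and every budget $k$,
    \[
        \Adaptive_k\le 38\,\Static_k.
    \]
    More precisely, the set $G_k$ obtained from $k$ steps of the greedy algorithm for $F$ satisfies $\Adaptive_k\le38\,F(G_k)$.
\end{theorem}

We obtain it from an inequality that compares any policy with any fixed seed set $S$.
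The inequality charges a constant times $F(S)$, plus a constant times the marginal value $F(v\mid S)$ for every seed $v$ that the policy uses.
An inequality of this shape, with a coefficient of order $\sqrt{k}$, underlies the undirected bound of~\cite{AzevedoH26}.
We state ours as Lemma~\ref{lem:fixed} and deduce Theorem~\ref{thm:main} in Section~\ref{sec:constant}.

The same inequality shows that any policy can be imitated, vertex by vertex, by sampling its seeds independently.

\begin{theorem}[Independent sampling]\label{thm:sampling}
    For every policy $\pi$ with seed probabilities $\mathbf{x}$ and every $u\in V$,
    \[
        \Pr(u\in C(\pi))\le 38\,\Pr(u\in C(S_{\mathbf{x}})).
    \]
\end{theorem}

Rounding $\mathbf{x}$ then extends the bound of $38$ to matroid constraints; see Corollary~\ref{cor:matroid}.

The probabilistic core of both theorems is the following estimate.
It depends only on the number of rounds, however many seeds are placed in each.

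\begin{theorem}[Few rounds]\label{thm:rounds}
    Let $\pi$ be a policy with $m\ge1$ rounds and seed probabilities $\mathbf{x}$.
    For every $S\subseteq V$ and every $\varepsilon\in(0,1)$,
    \[
        (1-\varepsilon)\,\E[\sigma(\pi)]\le\sum_{v\in V}x_vF(v\mid S)+\left(1+\frac{5\ln(2m+1)}{8\varepsilon}\right)F(S).
    \]
\end{theorem}

To prove it, we search backward from a target vertex and follow the conditional probability that $S$ activates the target.
We compare this martingale with the one that arises when the arcs leaving the active set are resampled and hidden from the search.
Along the same search, the steps of the second martingale are never larger than those of the first.
A single quadratic variation thus controls all rounds at once, and an exponential inequality makes the union bound over rounds cheap.
The proof is in Section~\ref{sec:rounds}.

With $m=k$, Theorem~\ref{thm:rounds} already gives a gap of $\mathcal{O}(\log k)$.
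To reach a constant, we apply it to an auxiliary policy that repeatedly buys the most profitable batch of seeds at given prices.
The first $m$ batches gain only $\mathcal{O}(\log m)$ times a reference value in total, so one of them gains a tiny fraction of that value.
This batch becomes the reference for the next phase, in which prices are slightly higher.
The gains decay geometrically, the prices stay bounded, and in the limit no remaining vertex is worth more than its price.
We carry this out in Section~\ref{sec:depletion}.

Table~\ref{tab:results} compares the bounds.
We have made only a modest effort to optimize the constant.

\begin{table}[ht]
    \centering
    \begin{tabular}{lllc}
        \toprule
        Graph Class & Constraint & Previous Upper Bounds & This Work\\
        \midrule
        Undirected & Budget $k$ & $5\sqrt{k}$, \ $\mathcal{O}(\log n/\log\log n)$~\cite{AzevedoH26} & $38$\\
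        Directed & Budget $k$ & $k$, \ $\mathcal{O}(\log n/\log\log n)$~\cite{AzevedoH26} & $38$\\
        Undirected & Matroid of rank $r$ & $5\sqrt{r}$~\cite{AzevedoH26} & $38$\\
        Directed & Matroid of rank $r$ & $r$ & $38$\\
        \bottomrule
    \end{tabular}
    \caption{Upper bounds on the gap with full-adoption feedback. The bounds $k$ and $r$ are elementary. By the lower bound of~\cite{AzevedoH26}, the worst-case gap on directed graphs is at least $2.618$.}
    \label{tab:results}
\end{table}

\subsection{Related Work}

\paragraph{Influence Maximization.}
Golovin and Krause~\cite{GolovinK11} showed that the adaptive greedy policy is a $(1-1/e)$-approximation to the best adaptive policy under full-adoption feedback.
Esfandiari, Karbasi, and Mirrokni~\cite{EsfandiariKM21} showed that polylogarithmically many rounds of feedback suffice to come close to this guarantee for adaptive submodular objectives.
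Theorem~\ref{thm:main} says that, for influence maximization, a constant factor needs no feedback at all.
The backward search that we use generates the reverse reachable sets on which the fast algorithms of Borgs, Brautbar, Chayes, and Lucier~\cite{BorgsBCL14} are built.

\paragraph{Adaptivity Gaps.}
When the outcomes of different items are independent, the gap for monotone submodular objectives is $e/(e-1)$ under a matroid constraint~\cite{AsadpourN16} and $2$ under prefix-closed constraints~\cite{BradacSZ19}.
For influence maximization, a constant gap was known under \emph{myopic} feedback, which reveals only the arcs leaving each seed~\cite{PengC19}.

The work closest to ours is~\cite{AzevedoH26}, and we borrow two ideas from it.
One is to bound a policy through the marginal values of its seeds with respect to a fixed set, in the spirit of Vondr\'ak's bound on the concave closure~\cite{Vondrak07}, and to pass from there to independent sampling and matroids.
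The other is \emph{depletion}: seed batches until no valuable vertex is left, and then replay the policy on what remains.
Their depletion uses a fixed threshold and is analyzed by a union bound over vertices.
The increasing prices and the analysis through Theorem~\ref{thm:rounds} are new here.
Their bound of $2$ for bi-directed forests remains better than ours on that class.

\paragraph{Exploration Martingales.}
Martingales attached to the exploration of a cluster are a classical tool in percolation, used for instance by Aizenman, Kesten, and Newman~\cite{AizenmanKN87}.
Resampling the edges that a decision tree has queried is central to the work of O'Donnell, Saks, Schramm, and Servedio~\cite{OSSS05} and of Gladkov~\cite{Gladkov24}.
The exponential supermartingale in Section~\ref{sec:rounds} is due to Delyon~\cite{Delyon09}, who refined one of Bercu and Touati~\cite{BercuT08}.
The undirected bound of~\cite{AzevedoH26} rests on Gladkov's three-point inequality~\cite{Gladkov24} and on the recently proved inequality of Kozma and Nitzan~\cite{KozmaN24,Gouere26}.
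Our proof uses neither, and it never needs connections to be symmetric.

\section{An Upper Bound of 38 for Directed Graphs}\label{sec:constant}

This section derives Theorems~\ref{thm:main} and~\ref{thm:sampling} from the following lemma, whose proof occupies Sections~\ref{sec:rounds} and~\ref{sec:depletion}.

\begin{lemma}\label{lem:fixed}
    For every policy $\pi$ with seed probabilities $\mathbf{x}$ and every $S\subseteq V$,
    \[
        \E[\sigma(\pi)]\le 34\,F(S)+15\sum_{v\in V}x_vF(v\mid S).
    \]
\end{lemma}

Both derivations are the standard analysis of greedy maximization, first in discrete and then in continuous time~\cite{NemhauserWF78,CalinescuCPV11}.
Since $\ln(19/2)<2.26<34/15$, we have
\begin{equation}\label{eq:38}
    \frac{1-e^{-34/15}}{34}>\frac{1-2/19}{34}=\frac1{38}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Let $G_0=\emptyset$, and let $G_{t+1}$ be obtained from $G_t$ by adding a vertex $v$ that maximizes $F(v\mid G_t)$.
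    An optimal policy in $\Pi_k$ has $\sum_vx_v\le k$, so Lemma~\ref{lem:fixed} gives
    \[
        \Adaptive_k\le34\,F(G_t)+15k\bigl(F(G_{t+1})-F(G_t)\bigr).
    \]
    In terms of $d_t=\Adaptive_k/34-F(G_t)$, this reads $d_{t+1}\le(1-34/(15k))\,d_t$.
    If $d_t\le0$ for some $t\le k$, then $F(G_k)\ge\Adaptive_k/34$ by monotonicity.
    Otherwise, $d_{t+1}\le e^{-34/(15k)}d_t$ for all $t<k$.
    Hence $d_k\le e^{-34/15}d_0$, and \eqref{eq:38} gives $F(G_k)\ge\Adaptive_k/38$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
    Give weight $1$ to $u$ and weight $0$ to all other vertices, so that $F(S)=\Pr(u\in C(S))$.
    For $t\in[0,1]$, let $\phi(t)=\E[F(S_{t\mathbf{x}})]$.
    Differentiating this polynomial and using the monotonicity of $F$ gives
    \[
        \phi'(t)=\sum_{v\in V}x_v\,\E\bigl[F(S_{t\mathbf{x}}\cup\{v\})-F(S_{t\mathbf{x}}\setminus\{v\})\bigr]
        \ge\sum_{v\in V}x_v\,\E\bigl[F(v\mid S_{t\mathbf{x}})\bigr].
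    \]
    Averaging Lemma~\ref{lem:fixed} over $S=S_{t\mathbf{x}}$ therefore yields $\E[\sigma(\pi)]\le34\,\phi(t)+15\,\phi'(t)$.
    We multiply by $e^{34t/15}$ and integrate over $[0,1]$.
    As $\phi(0)=0$, the result is $\phi(1)\ge(1-e^{-34/15})\,\E[\sigma(\pi)]/34$, and \eqref{eq:38} completes the proof.
\end{proof}

\medskip
\noindent
\textbf{Matroid Constraints.}
For a matroid $\calM$ on $V$, let $\Static_{\calM}$ be the maximum of $F$ over independent sets.
Let $\Adaptive_{\calM}$ be the best value of a policy whose seeds always form an independent set.
The seed probabilities $\mathbf{x}$ of such a policy lie in the convex hull of the indicator vectors of independent sets.
For any $\mathbf{x}$ in this polytope and any monotone submodular $F$, pipage or swap rounding shows that some independent set $I$ has $F(I)\ge\E[F(S_{\mathbf{x}})]$~\cite{CalinescuCPV11,ChekuriVZ10}.
Summing Theorem~\ref{thm:sampling} over $u$ with weights $w_u$ now gives the following.

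\begin{corollary}[Matroid constraints]\label{cor:matroid}
    For every instance and every matroid $\calM$ on $V$,
    \[
        \Adaptive_{\calM}\le38\,\Static_{\calM}.
    \]
\end{corollary}

\section{A Logarithmic Bound in the Number of Rounds}\label{sec:rounds}

We now prove Theorem~\ref{thm:rounds}, one target vertex at a time.
For the whole section, fix $u\in V$ and $S\subseteq V$, and let
\[
    \calE=\{u\in C(S)\}
    \qquad\text{and}\qquad
    q=\Pr(\calE).
\]

\begin{lemma}\label{lem:target}
    For every policy $\pi$ with $m\ge1$ rounds and seed probabilities $\mathbf{x}$, and every $\varepsilon\in(0,1)$,
    \[
        (1-\varepsilon)\Pr(u\in C(\pi))\le\sum_{v\in V}x_v\Pr\bigl(u\in C(v)\setminus C(S)\bigr)+\left(1+\frac{5\ln(2m+1)}{8\varepsilon}\right)q.
    \]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rounds}]
    Multiply the inequality of Lemma~\ref{lem:target} by $w_u$ and sum over $u\in V$.
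    The marginal values appear because $\sum_uw_u\Pr(u\in C(v)\setminus C(S))=F(v\mid S)$.
\end{proof}

Here is the idea behind Lemma~\ref{lem:target}.
Suppose that a seed $v$ activates $u$ at a time when the active set is $W$, and resample the arcs with tail in $W$.
The seed still reaches $u$.
If $S$ does not reach $u$ in the resampled graph, the activation is paid for by the marginal value of $v$.
It remains to bound the probability that $S$ does reach $u$ after resampling, and we do so by exploring the graph from $u$.

\medskip
\noindent
\textbf{The Backward Search.}
Fix an order on $V^2$.
Given an arc set $B$, the \emph{backward search} maintains a set $Q$ of vertices, starting from $Q=\{u\}$.
As long as some arc with head in $Q$ and tail outside $Q$ has not been queried, it queries the first such arc.
If that arc belongs to $B$, its tail is added to $Q$.

The \emph{transcript} $\Theta(B)$ is the list of pairs $(e_t,\omega_t)$, where $e_t=(y_t,z_t)$ is the $t$-th queried arc and $\omega_t=\ind\{e_t\in B\}$.
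We write $Q_t$ for the set $Q$ after $t$ queries.
Both $Q_{t-1}$ and $e_t$ are determined by the first $t-1$ answers.
The final set $Q$ of a transcript $\theta$ is denoted by $R(\theta)$.
Thus $R(\Theta(B))$ is the set of vertices that reach $u$ in $B$.

For $W\subseteq V\setminus\{u\}$, let $A^W$ be the set of live arcs with tail outside $W$, and put
\[
    \Theta^W=\Theta(A^W)
    \qquad\text{and}\qquad
    h_W(\theta)=\Pr(\calE\mid\Theta^W=\theta).
\]
The search that produces $\Theta^W$ answers $0$ for every arc with tail in $W$ without looking at it, so $Q$ never meets $W$.
The event $\calE$, on the other hand, refers to all of $A$, including these hidden arcs.
We abbreviate $\Theta^\emptyset=\Theta(A)$ to $\Theta$.

\medskip
\noindent
\textbf{Pivotal Arcs.}
Consider a transcript $\theta$ and one of its steps $t$.
Define a random arc set $B_t^W$ as follows:
\begin{itemize}
    \item for $s<t$ with $y_s\notin W$, the arc $e_s$ is present if and only if $\omega_s=1$;
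    \item the arc $e_t$ is absent;
    \item every other arc $a$ is present independently with probability $p_a$.
\end{itemize}
Let $\delta_t^W(\theta)$ be the probability that, in $B_t^W$, the set $S$ reaches $y_t$ but reaches no vertex of $Q_{t-1}$.
We write $\delta_t=\delta_t^\emptyset$.
The next lemma says that hiding arcs can only make a query less important.

\begin{lemma}\label{lem:pivotal}
    If $\omega_s=0$ at every step $s$ of $\theta$ with $y_s\in W$, then $\delta_t^W(\theta)\le\delta_t(\theta)$ for every step $t$.
\end{lemma}

\begin{proof}
    Deleting from $B_t^W$ the arcs $e_s$ with $s<t$ and $y_s\in W$ produces a set distributed as $B_t^\emptyset$.
    All deleted arcs have their heads in $Q_{t-1}$.
    If $S$ does not reach $Q_{t-1}$ in $B_t^W$, then no path from $S$ uses one of them, and the deletion does not change the set of vertices that $S$ reaches.
    Under this coupling, the event defining $\delta_t^W(\theta)$ therefore implies the event defining $\delta_t(\theta)$.
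\end{proof}

\medskip
\noindent
\textbf{One Variation for All Martingales.}
Define the \emph{variation} of a transcript $\theta$ by
\[
    \calV(\theta)=\frac13\sum_t\delta_t(\theta)^2\Bigl((\omega_t-p_{e_t})^2+2p_{e_t}(1-p_{e_t})\Bigr).
\]
It is essential that $\calV$ does not involve $W$.
We also use the nonnegative function $\psi(z)=e^z-1-z$.

\begin{lemma}\label{lem:martingale}
    We have $\E[\calV(\Theta)]\le q$.
    Moreover, for every $W\subseteq V\setminus\{u\}$ and every $\lambda>0$,
    \[
        \E\left[\psi\left(\lambda\bigl(h_W(\Theta^W)-q\bigr)-\frac{\lambda^2}{2}\calV(\Theta^W)\right)\right]\le\frac{\lambda^2}{2}\,\E\bigl[\calV(\Theta^W)\bigr].
    \]
\end{lemma}

\begin{proof}
    Let $\calG_t$ be generated by the first $t$ steps of $\Theta^W$, and let $M_t=\Pr(\calE\mid\calG_t)$.
    This martingale starts at $q$ and ends at $h_W(\Theta^W)$ after at most $n^2$ steps.
    Write $\xi_t=M_t-M_{t-1}$, which is zero once the search has ended.

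    The first $t-1$ steps reveal exactly the states of the arcs $e_s$ with $s<t$ and $y_s\notin W$.
    Given $\calG_{t-1}$, the set $A\setminus\{e_t\}$ is therefore distributed as $B_t^W$ and is independent of the state of $e_t$.
    The set $Q_{t-1}$ contains $u$, and each of its vertices reaches $u$ along arcs already revealed to be live.
    Hence $\calE$ holds if and only if $S$ reaches $Q_{t-1}$.
    It follows that the state of $e_t$ decides $\calE$ exactly when, without $e_t$, the set $S$ reaches $y_t$ but not $Q_{t-1}$.
    Consequently,
    \begin{equation}\label{eq:increments}
        \xi_t=
        \begin{cases}
            (\omega_t-p_{e_t})\,\delta_t^W(\Theta^W) & \text{if } y_t\notin W,\\
            0 & \text{if } y_t\in W.
        \end{cases}
    \end{equation}
    In the first case, $\omega_t$ is a Bernoulli variable with mean $p_{e_t}$ given $\calG_{t-1}$.

    For $W=\emptyset$, the martingale ends at $\ind_{\calE}$, because $\calE=\{S\cap R(\Theta)\ne\emptyset\}$.
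    By \eqref{eq:increments} and the orthogonality of martingale increments,
    \[
        \E[\calV(\Theta)]=\sum_t\E[\xi_t^2]=\operatorname{Var}(\ind_{\calE})\le q.
    \]

    For general $W$, combining \eqref{eq:increments} with Lemma~\ref{lem:pivotal} gives the pointwise bound
    \begin{equation}\label{eq:domination}
        \frac13\sum_t\bigl(\xi_t^2+2\,\E[\xi_t^2\mid\calG_{t-1}]\bigr)\le\calV(\Theta^W).
    \end{equation}
    We now follow Delyon~\cite{Delyon09}.
    For all real $z$, we have $e^{z-z^2/6}\le1+z+z^2/3$.
    Indeed, the function $\ln(1+z+z^2/3)-z+z^2/6$ vanishes at $0$, and its derivative $z^3/(9+9z+3z^2)$ has the sign of $z$.
    Taking $z=\lambda\xi_t$ gives
    \[
        \E\Bigl[e^{\lambda\xi_t-\lambda^2\xi_t^2/6}\Bigm|\calG_{t-1}\Bigr]
        \le1+\frac{\lambda^2}{3}\E[\xi_t^2\mid\calG_{t-1}]
        \le\exp\left(\frac{\lambda^2}{3}\E[\xi_t^2\mid\calG_{t-1}]\right).
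    \]
    Iterating over $t$, we obtain
    \[
        \E\left[\exp\left(\lambda\sum_t\xi_t-\frac{\lambda^2}{6}\sum_t\bigl(\xi_t^2+2\,\E[\xi_t^2\mid\calG_{t-1}]\bigr)\right)\right]\le1.
    \]
    Let $X$ be the argument of $\psi$ in the statement.
    The last display and \eqref{eq:domination} show that $\E[e^X]\le1$.
    Since $\E[h_W(\Theta^W)]=q$, we conclude that $\E[\psi(X)]\le-\E[X]=\lambda^2\,\E[\calV(\Theta^W)]/2$.
\end{proof}

\medskip
\noindent
\textbf{Summing Over the Rounds.}
We now apply Lemma~\ref{lem:martingale} with $W$ equal to the active set before each round.

\begin{proof}[Proof of Lemma~\ref{lem:target}]
    The claim is linear in the law of the policy, so we may fix its external randomness.
    Let $\calE_j=\{u\in D_j\setminus D_{j-1}\}$.
    These events are disjoint, and their probabilities sum to $P=\Pr(u\in C(\pi))$.
    Put $L=\ln(2m+1)$ and $\lambda=L/\varepsilon$.

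    Fix a history $\calH$ before round $j$ that has positive probability and whose active set $W=D_{j-1}$ does not contain $u$.
    It determines the set $T=T_j\setminus W$.
    On $\calH$, no arc from $W$ to $V\setminus W$ is live.
    By induction on its steps, the search in $A$ never adds a vertex of $W$ to $Q$ and answers $0$ for every arc with tail in $W$.
    Thus $\Theta=\Theta^W$ on $\calH$.
    Since $\Theta^W$ depends only on arcs with tail outside $W$, property \eqref{eq:fresh} shows that
    \begin{equation}\label{eq:law}
        \text{the law of $\Theta$ given $\calH$ equals the unconditional law of $\Theta^W$.}
    \end{equation}
    On the event $\{u\notin D_{j-1}\}$, we may therefore define
    \[
        Y_j=h_{D_{j-1}}(\Theta)
        \qquad\text{and}\qquad
        X_j=\lambda(Y_j-q)-\frac{\lambda^2}{2}\calV(\Theta).
    \]
    Elsewhere, we set $X_j=Y_j=0$.

    On $\calH$, the event $\calE_j$ occurs if and only if $T$ meets $R(\Theta)$.
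    We use \eqref{eq:law}, split according to $\calE$, and use \eqref{eq:law} again:
    \begin{align*}
        \Pr(\calE_j\mid\calH)
        &=\Pr\bigl(T\cap R(\Theta^W)\ne\emptyset\bigr)\\
        &=\Pr\bigl(T\cap R(\Theta^W)\ne\emptyset,\ u\notin C(S)\bigr)+\E\bigl[h_W(\Theta^W)\,\ind\{T\cap R(\Theta^W)\ne\emptyset\}\bigr]\\
        &\le\sum_{v\in T}\Pr\bigl(u\in C(v)\setminus C(S)\bigr)+\E\bigl[Y_j\ind_{\calE_j}\mid\calH\bigr].
    \end{align*}
    The inequality holds because every vertex of $R(\Theta^W)$ reaches $u$ in $A$.
    In any execution, a vertex belongs to $T_j\setminus D_{j-1}$ for at most one $j$.
    Averaging over histories and summing over rounds thus gives
    \begin{equation}\label{eq:split}
        P\le\sum_{v\in V}x_v\Pr\bigl(u\in C(v)\setminus C(S)\bigr)+\sum_{j=1}^m\E\bigl[Y_j\ind_{\calE_j}\bigr].
    \end{equation}

    It remains to bound the last sum.
    By \eqref{eq:law} and Lemma~\ref{lem:martingale}, we have $\E[\psi(X_j)\mid\calH]\le\lambda^2\,\E[\calV(\Theta)\mid\calH]/2$.
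    Since $\psi(0)=0$ and $\calV\ge0$, averaging over histories gives
    \begin{equation}\label{eq:psi}
        \E[\psi(X_j)]\le\frac{\lambda^2}{2}\,\E[\calV(\Theta)]\le\frac{\lambda^2q}{2}.
    \end{equation}
    For $b>0$, the concave function $z-\psi(z)/b$ is largest at $z=\ln(1+b)$.
    Its value there is $b^{-1}\int_0^b\ln(1+s)\,ds$, which is at most $\ln(1+b/2)$ by Jensen's inequality.
    With $b=4m$, this says that $z\le L+\psi(z)/(4m)$ for all real $z$.
    Taking $z=X_j$, we find that on $\calE_j$,
    \[
        \lambda Y_j\le L+\frac{\psi(X_j)}{4m}+\lambda q+\frac{\lambda^2}{2}\calV(\Theta).
    \]
    We take expectations over $\calE_j$ and sum over $j$.
    The second term is bounded by \eqref{eq:psi} in each round.
    The other three terms do not depend on $j$, so they are counted only once, as the events $\calE_j$ are disjoint.
    This gives
    \[
        \lambda\sum_{j=1}^m\E\bigl[Y_j\ind_{\calE_j}\bigr]\le LP+\frac{\lambda^2q}{8}+\lambda q+\frac{\lambda^2q}{2}.
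    \]
    Dividing by $\lambda=L/\varepsilon$ bounds the sum by $\varepsilon P+(1+5L/(8\varepsilon))\,q$.
    Substituting in \eqref{eq:split} proves the lemma.
\end{proof}

\section{Depletion at Increasing Prices}\label{sec:depletion}

This section proves Lemma~\ref{lem:fixed}.
Fix $S\subseteq V$, and give each vertex $v$ the \emph{cost} $c_v=F(v\mid S)\ge0$.
Costs always refer to the original instance and never change.
We write $c(T)=\sum_{v\in T}c_v$.

Let $U\subseteq V$, and let $\tau>0$ be a \emph{price} per unit of cost.
We call $T\subseteq U$ \emph{$\tau$-stable in $U$} if $F_U(v\mid T)\le\tau c_v$ for every $v\in U$.
For example, $S$ is $1$-stable in $V$.
The \emph{$\tau$-batch} of $U$ is a set
\[
    T_\tau(U)\in\operatorname*{arg\,max}_{T\subseteq U}\ \bigl(F_U(T)-\tau c(T)\bigr),
\]
with ties broken by a fixed rule.
Adding a vertex cannot improve a maximizer, so $T_\tau(U)$ is $\tau$-stable in $U$.
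Comparing it with the empty set gives
\begin{equation}\label{eq:profit}
    \tau\,c(T_\tau(U))\le F_U(T_\tau(U)).
\end{equation}

Let $\rho(U,\tau,m)$ be the policy with $m$ rounds, on the instance induced on $U$, that seeds the $\tau$-batch of the currently inactive set in every round.
The \emph{gain} of a round is the weight that it newly activates.
A stable set limits the total gain of this policy at any higher price.

\begin{lemma}\label{lem:phase}
    Let $T$ be $\tau$-stable in $U$.
    Let $m\ge1$, $\varepsilon\in(0,1/2)$, and $\tau'=\tau/(1-2\varepsilon)$.
    Then the expected total gain of $\rho(U,\tau',m)$ is at most $K(\varepsilon,m)\,F_U(T)$, where
    \[
        K(\varepsilon,m)=\frac1\varepsilon+\frac{5\ln(2m+1)}{8\varepsilon^2}.
    \]
\end{lemma}

\begin{proof}
    Let $\Gamma$ be the expected total gain, and let $\mathbf{x}$ be the seed probabilities of the policy.
    By \eqref{eq:fresh}, a round that starts with inactive set $U'$ has conditional expected gain $F_{U'}(T_{\tau'}(U'))$.
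    Summing \eqref{eq:profit} over the rounds thus gives $\tau'\sum_vx_vc_v\le\Gamma$.
    By stability,
    \[
        \sum_{v\in U}x_vF_U(v\mid T)\le\tau\sum_{v\in U}x_vc_v\le(1-2\varepsilon)\,\Gamma.
    \]
    Theorem~\ref{thm:rounds}, applied to the instance induced on $U$ and the set $T$, now gives
    \[
        (1-\varepsilon)\,\Gamma\le(1-2\varepsilon)\,\Gamma+\varepsilon K(\varepsilon,m)\,F_U(T).
    \]
    Rearranging proves the claim.
\end{proof}

Since $K(\varepsilon,m)$ grows only logarithmically in $m$, some round has an expected gain far below $F_U(T)$ when $m$ is large.
Algorithm~\ref{alg:depletion} stops just before that round, and uses the batch that it would have seeded as the stable set for the next phase.
Its parameters, for $i\ge0$, are
\[
    \varepsilon_i=\frac{4}{3^{i+2}},
    \qquad
    m_i=4000\cdot12^i,
    \qquad
    \tau_0=1,
    \qquad
    \tau_{i+1}=\frac{\tau_i}{1-2\varepsilon_i}.
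\]
The algorithm serves only the analysis, so its running time and its number of seeds do not matter.

\begin{algorithm}[t]
    \caption{Depletion at increasing prices}
    \label{alg:depletion}
    \begin{algorithmic}
        \State $U_0\gets V$ and $S_0\gets S$
        \For{$i=0,1,2,\dots$}
            \State Let $j\le m_i$ be a round of $\rho(U_i,\tau_{i+1},m_i)$ with the smallest expected gain, given $U_i$
            \State Execute the first $j-1$ rounds of this policy
            \State $U_{i+1}\gets$ the set of vertices that are still inactive
            \State $S_{i+1}\gets T_{\tau_{i+1}}(U_{i+1})$
        \EndFor
    \end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:depletion}
    In Algorithm~\ref{alg:depletion}, for every $i\ge0$, the set $S_i$ is $15$-stable in $U_i$, and the expected weight of $V\setminus U_i$ is at most $34\,F(S)$.
    Moreover, $\E[F_{U_i}(S_i)]\to0$ as $i\to\infty$.
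\end{lemma}

\begin{proof}
    By construction, $S_i$ is $\tau_i$-stable in $U_i$.
    Since $\sum_{\ell\ge3}2\varepsilon_\ell=4/81$, we have
    \[
        \frac1{\tau_i}\ge\prod_{\ell\ge0}(1-2\varepsilon_\ell)\ge\frac19\cdot\frac{19}{27}\cdot\frac{73}{81}\cdot\frac{77}{81}=\frac{106799}{1594323}>\frac1{15}.
    \]
    This proves the first claim.

    Let $K_i=K(\varepsilon_i,m_i)$.
    We have $\ln(2m_i+1)\le\ln8001+i\ln12\le9+3i\le9\,(4/3)^i$, and hence
    \[
        1\le K_i\le\frac94\cdot3^i+\frac{405}{128}\cdot9^i\cdot9\,(4/3)^i\le30.75\cdot12^i.
    \]
    Put $g_i=K_i\,\E[F_{U_i}(S_i)]$.
    Condition on the history before phase $i$.
    By \eqref{eq:fresh}, the arcs inside $U_i$ have their original law, so Lemma~\ref{lem:phase} applies.
    It bounds the expected total gain of all $m_i$ rounds by $K_iF_{U_i}(S_i)$.
    The rounds that are executed gain no more than this.
    The expected gain of round $j$ equals the conditional expectation of $F_{U_{i+1}}(S_{i+1})$, and by the choice of $j$ it is at most $K_iF_{U_i}(S_i)/m_i$.

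    Averaging over histories, the expected weight of $U_i\setminus U_{i+1}$ is at most $g_i$, and
    \[
        g_{i+1}\le\frac{K_{i+1}}{m_i}\,g_i\le\frac{30.75\cdot12}{4000}\,g_i=0.09225\,g_i.
    \]
    As $g_0\le30.75\,F(S)$, we get
    \[
        \sum_{i\ge0}g_i\le\frac{30.75}{1-0.09225}\,F(S)\le34\,F(S),
    \]
    which proves the second claim.
    Finally, $\E[F_{U_i}(S_i)]\le g_i\to0$.
\end{proof}

It remains to replay the given policy after the depletion.

\begin{proof}[Proof of Lemma~\ref{lem:fixed}]
    Fix $i$, and run the first $i$ phases of Algorithm~\ref{alg:depletion}.
    Run $\pi$ on the same realization $A$, giving it only its own feedback.
    Let $T_j$ and $D_j$ denote its seed sets and active sets.
    By Lemma~\ref{lem:depletion}, the vertices of $C(\pi)$ outside $U_i$ have expected weight at most $34\,F(S)$.

    To bound the weight inside $U_i$, observe that monotonicity and stability give, for every $v\in U_i$,
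    \begin{equation}\label{eq:residual}
        F_{U_i}(v)\le F_{U_i}(S_i)+F_{U_i}(v\mid S_i)\le F_{U_i}(S_i)+15c_v.
    \end{equation}
    Condition on the history of the depletion and on the history of $\pi$ before round $j$, and let $Z_j=U_i\setminus D_{j-1}$.
    By \eqref{eq:fresh}, applied to the joint history, no live arc enters $Z_j$ from outside, and the arcs inside $Z_j$ have their original law.
    The vertices of $U_i$ that $\pi$ newly activates in round $j$ therefore have conditional expected weight
    \[
        F_{Z_j}(T_j\cap Z_j)\le\sum_{v\in T_j\cap Z_j}F_{U_i}(v)\le\sum_{v\in T_j\cap Z_j}\bigl(F_{U_i}(S_i)+15c_v\bigr).
    \]
    The first inequality uses submodularity and $Z_j\subseteq U_i$, and the second is \eqref{eq:residual}.
    The sets $T_j\cap Z_j$ are pairwise disjoint and consist of seeds of $\pi$.
    Summing over $j$ and taking expectations gives
    \[
        \E[\sigma(\pi)]\le34\,F(S)+n\,\E[F_{U_i}(S_i)]+15\sum_{v\in V}x_vc_v.
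    \]
    By Lemma~\ref{lem:depletion}, the middle term vanishes as $i\to\infty$.
    Since $c_v=F(v\mid S)$, the lemma follows.
\end{proof}

\section{Conclusion}

In the independent cascade model, full-adoption feedback is worth at most a constant factor, on every graph and under every matroid constraint.
Two steps led to this result.
A comparison of exploration martingales limited the value of $m$ rounds of feedback to a factor $\mathcal{O}(\log m)$, and depletion at increasing prices turned this slow growth into a constant.
The feedback entered only through property \eqref{eq:fresh}, so the bounds also hold for policies that see the state of every arc leaving an active vertex.

We leave three questions open.
First, what is the exact worst-case gap?
It lies between $(3+\sqrt5)/2$~\cite{AzevedoH26} and $38$, and we expect the upper end to be far from tight.
Second, is the worst-case gap strictly smaller for undirected graphs, where percolation inequalities offer additional structure?
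Third, does a constant bound hold in the linear threshold model?
Property \eqref{eq:fresh} fails there, so our argument does not apply as it stands.

\section*{AI Methodology}
The proofs and the text of this paper were produced by Claude, an AI system.
They have not been refereed or formally verified.

\end{document}
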